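\documentclass[onecolumn,amsmath,amssymb]{revtex4}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\EE}{\mathcal{E}}

\begin{document}
\title{Exact leading violation of scale invariance in two-dimensional Bose gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A two-dimensional (2D) Bose field with contact interactions has no intrinsic length\cite{Pitaevskii97}. Accordingly, the measured phase space density of planar atomic gases depends on chemical potential and temperature almost only through their ratio\cite{Hung11,Yefsah11}. Quantum mechanics is expected to break this symmetry\cite{Olshanii10,Rancon12}, by an amount equal to the difference between the pressure $P$ and the energy density $e$. At positive temperature, this difference has been computed for the degenerate gas only within approximation schemes\cite{Rancon23}, and it is smaller than the error terms of the best rigorous equation of state\cite{DMS20,MS20}. Here we prove, from the many-body Hamiltonian in the thermodynamic limit, that
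$P-e=(\hbar^2/2m)(g^2/4\pi)[2n^2-(n-n_c)_+^2]$
to leading order in the coupling $g$, where $n$ is the density and $n_c$ its leading-order critical value. The law holds uniformly in the normal, fluctuation and superfluid regimes, for every repulsive potential of finite range, including hard discs. It gives the sharp asymptotic bound $g/4\pi$ on the relative violation of scale invariance. We also prove that density profiles at different temperatures collapse with enough accuracy to resolve the fluctuation region of the Berezinskii-Kosterlitz-Thouless (BKT) transition.
\end{abstract}

\maketitle

In a scale-invariant 2D gas, the phase space density $\tilde n=n\lambda_{dB}^2$ and the scaled pressure $\tilde P=P\lambda_{dB}^2/k_BT$ are functions of $\tilde\mu=\mu/k_BT$ alone, where $\lambda_{dB}$ is the thermal wavelength. Equivalently, $P=e$. Hung, Zhang, Gemelke and Chin\cite{Hung11} observed this collapse for cesium gases between 21 and 60~nK. Near the BKT transition\cite{Berezinskii72,Kosterlitz73} they also found the universal dependence on $(\tilde\mu-\tilde\mu_c)/g$ predicted by classical-field theory\cite{Prokofev01,Prokofev02}.

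The symmetry cannot be exact, since the 2D coupling depends logarithmically on energy\cite{Olshanii10,Rancon12}. The resulting anomaly $P-e$ is proportional to Tan's contact\cite{Tan08,Hofmann12,Rancon23}. The contact has been measured across the transition\cite{Zou21}, and its limiting values follow from Bogoliubov theory and the virial expansion. Between these limits, the thermodynamics has been computed with classical fields and with a truncated renormalization group\cite{Rancon12,Rancon23,Rabahi26}.

Rigorous results stop short of the anomaly, which is of order $g^2n^2$. The free energy is known to order $gn^2$, with a relative error that decays only like $\ln\ln(1/g)/\ln(1/g)$\cite{DMS20,MS20}. At the next order, the ground state energy is known\cite{Fournais24}, and at positive temperature there is an upper bound\cite{Haberberger26}. Derivations of classical-field theory\cite{LNR21,FKSS} treat finite systems rather than the thermodynamic limit.

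In this letter, we determine the anomaly at positive temperature, with a complete proof. We then use it to bound the deviation from data collapse, first for the pressure and then for the density. Finally, we relate it to the local density fluctuation.

We use units $\hbar=2m=k_B=1$, so that $\lambda_{dB}^2=4\pi/T$, and consider bosons in the plane with Hamiltonian
\begin{equation}
H=-\sum_i\Delta_i+\sum_{i<j}v(|x_i-x_j|).
\end{equation}
The potential $v\ge0$ vanishes beyond a range $R$ and may take the value $+\infty$. Its 2D scattering length $a>0$ is defined by the radial solution of $-2\Delta\phi+v\phi=0$, which is proportional to $\ln(r/a)$ for $r>R$.

The pressure $P(\mu,T)$ is taken in the thermodynamic limit and is convex. By an equilibrium state we mean any pair $(n,\sigma)$ of particle and entropy densities that is a subgradient of $P$, with $e=\mu n+T\sigma-P$. This includes every limit of finite-volume Gibbs averages, so we need not assume that the state is unique. With $\EE=\max(T,\mu)$ and $x_+=\max(x,0)$, define
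\begin{equation}
g=\frac{4\pi}{\ln[1/(a^2\EE)]},\qquad
n_c=\frac{T}{4\pi}\ln\frac1g,\qquad
W(n)=2n^2-(n-n_c)_+^2,\qquad
\epsilon=\left[\frac{\ln\ln(1/g)}{\ln(1/g)}\right]^{1/2}.
\end{equation}
The normalization of $g$ is that of Ref.~\cite{Hung11}. We fix a number $K\ge0$ and assume
\begin{equation}\label{hyp}
T>0,\qquad \mu\ge-KT,\qquad R^2\EE\le g^{1000}.
\end{equation}
The last condition holds for every fixed potential once $g$ is small, because $R^2\EE=(R/a)^2\ee^{-4\pi/g}$. It also admits weak potentials whose range is exponentially larger than $a$. The exponent has not been optimized.

\medskip\noindent\textbf{Theorem 1.} \textit{Under conditions (\ref{hyp}), for sufficiently small $g$, every equilibrium state satisfies}
\begin{equation}\label{main}
P-e=\frac{g^2}{4\pi}\left[2n^2-(n-n_c)_+^2\right]\left(1+O(\epsilon)\right).
\end{equation}
\textit{The threshold for $g$ and the constant in the error depend only on $K$. Moreover,}
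\begin{equation}\label{sharp}
0<\frac{P-e}{P}\le\frac{g}{4\pi}\left(1+O(\epsilon)\right),
\end{equation}
\textit{and the upper bound is attained asymptotically when $T^2/gn^2\to0$.}
\medskip

Equation~(\ref{main}) is what formal differentiation of the free energy of Refs.~\cite{DMS20,MS20} would suggest. Those results do not justify the differentiation, because their remainder exceeds the effect by the diverging factor $\epsilon^2/g$. The new content is the control of this derivative, uniformly from arbitrarily low temperature through the critical region into the normal gas.

The same analysis describes the comparison made in experiments, between two temperatures at equal $\tilde\mu$.

\medskip\noindent\textbf{Theorem 2.} \textit{Fix $S>1$, assume (\ref{hyp}), and let $g$ be sufficiently small. Write $\tilde n=\tilde n(\tilde\mu,T)$, $\tilde n_c=\ln(1/g)$ and $\delta=g^{3/2}\tilde n$. For $1/S\le s\le S$,}
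\begin{equation}\label{pcollapse}
\tilde P(\tilde\mu,sT)-\tilde P(\tilde\mu,T)
=-\left(\frac{g}{4\pi}\right)^2\left[2\tilde n^2-(\tilde n-\tilde n_c)_+^2\right]\left(\ln s+O(\epsilon)\right),
\end{equation}
\begin{equation}\label{ncollapse}
\tilde n(\tilde\mu-\delta,T)-C\sqrt g\,\tilde n\;\le\;\tilde n(\tilde\mu,sT)\;\le\;\tilde n(\tilde\mu+\delta,T)+C\sqrt g\,\tilde n .
\end{equation}
\textit{The constants depend only on $K$ and $S$. If the density is not unique, any equilibrium value may be used.}
\medskip

The fluctuation region has width of order $g$ around the predicted point $\tilde\mu_c=(g/\pi)\ln(\xi_\mu/g)$, where $\xi_\mu$ is a constant\cite{Prokofev01}. In this region $\tilde n=O(\ln(1/g))$. Equation~(\ref{ncollapse}) therefore shows that, in the universal coordinates $(\tilde\mu-\tilde\mu_c)/g$ and $\tilde n-\tilde n_c$, the profiles at $T$ and $sT$ lie within a distance $O(\sqrt g\ln(1/g))$ of each other. This does not follow from Refs.~\cite{DMS20,MS20}, whose uncertainty in $\tilde P$ is larger than the whole universal contribution of order $g$.

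On the superfluid side, the absolute violation survives the weak-coupling limit. For fixed $v$, $\tilde\mu$ and $s$,
\begin{equation}\label{limit}
\lim_{T\to0}\left[\tilde P(\tilde\mu,sT)-\tilde P(\tilde\mu,T)\right]=-\tfrac14\,\tilde\mu_+^2\ln s ,
\end{equation}
whatever the potential. The relative change is still small, because $\tilde P\simeq\pi\tilde\mu^2/g$. If the leading term is extrapolated to $g=0.26$ and $s=60/21$, as in Ref.~\cite{Hung11}, it amounts to about $2\%$.

The function $W$ has a direct meaning in terms of fluctuations. For the weak step potentials used in the proof, we show that the pair density $n^2+\delta n^2$, averaged over the range of the potential, equals $W(n)(1+O(\epsilon))$. The quasi-condensate combination\cite{Prokofev02,Hung11} $n^2-\delta n^2$ then equals $(n-n_c)_+^2+O(\epsilon n^2)$.

These statements concern a strictly 2D gas and are asymptotic, so they supply no numerical error bar at experimental couplings. The slow rate $\epsilon$ is inherited from Ref.~\cite{DMS20}. We do not prove that a BKT transition occurs, and we do not compute the universal density profile.

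In summary, scale invariance of the dilute 2D Bose gas holds in all three regimes up to an anomaly of order $g^2n^2$, whose coefficient is given by Eq.~(\ref{main}). To our knowledge, this is the first proof of its size at positive temperature. A more accurate free energy would improve the rate $\epsilon$ through the same argument.

\section*{Methods Summary}

Multiplying $\mu$ and $T$ by $s$ is equivalent to dilating the potential. The pressure is convex in the strength of a potential, but no such property is available for dilations. We therefore replace the dilated potential by a weak step of equal scattering length, and show that the pressure changes by only $O(g^7)\EE^2$. A dilation then becomes a change of the height of the step.

Convexity in the height turns the known first-order free energy into an estimate of its derivative. Convexity in $s$ transfers this estimate back to the original gas. Both steps use the classical argument of Griffiths\cite{Griffiths64}.

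Softening a potential at fixed scattering length has been used for upper bounds on the energy\cite{Fournais24,Haberberger26}. We need the comparison in both directions. We obtain it from a quantitative form of the short-time pair approximation familiar from path-integral methods\cite{Ceperley95}.

\section*{Methods}

\subsection{Conventions and reference potentials.}

Rescale lengths so that $\EE=1$. Then $T\le1$, $\mu\le1$, $g=2\pi/\ln(1/a)$ and $R\le g^{500}$. Throughout, $g$ is small, and $C,c>0$ depend only on $K$ and $S$. For Theorem 1 take $S=2$.

Let $Z_L(\mu,T)$ be the grand partition function in a Dirichlet square of side $L$. We use the standard facts\cite{Ruelle69,Robinson71} that $P=\lim L^{-2}T\ln Z_L$ exists, that it is independent of the boundary conditions, and that $P=\sup_n[\mu n-f(n)]$, where the free energy density $f$ is convex.

Set $b=g^{450}$. Call a repulsive potential \textit{admissible} if it vanishes beyond $b$ and its scattering length $a'$ gives a coupling $\gamma=2\pi/\ln(1/a')$ in $(g/2,2g)$. We use three admissible families.

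The first consists of hard discs of diameter $a'$.

The second consists of the dilates $v_s(r)=s^{-1}v(r/\sqrt s)$, $1/S\le s\le S$, with scattering length $\sqrt s\,a$. A change of variables gives
\begin{equation}\label{dilate}
s^{-2}P_v(s\mu',sT)=P_{v_s}(\mu',T),\qquad
\gamma_s=g+\frac{g^2}{4\pi}(1+O(g))\ln s .
\end{equation}

The third consists of the steps $w_\alpha=\alpha b^{-2}\mathbf 1_{r\le b}$. Inside the step, the scattering solution is $I_0(zr/b)$ with $z^2=\alpha/2$. Hence $y=1/\ln(b/a')=zI_1(z)/I_0(z)=\alpha/4+O(\alpha^2)$, which is analytic in $\alpha$. Since $\gamma=2\pi y/[1+y\ln(1/b)]$,
\begin{equation}\label{born}
\gamma'(\alpha)=\frac\pi2\left[1+O(g\ln(1/g))\right],\qquad 0\le\alpha\le2g .
\end{equation}
Every admissible potential thus shares its scattering length with one step. The pressure $\Pi(\alpha)$ of $w_\alpha$ is convex in $\alpha$, by the Gibbs variational principle.

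\subsection{Reduction to a finite box.}

\noindent\textbf{Lemma 1.} \textit{For an admissible potential,}
\begin{align}
0\le T'\ln Z_L(\mu',T')&\le CL^2/g &&(L\ge1,\ \mu'\le5,\ T'\le2),\label{apriori}\\
|P(\mu',T)-L^{-2}T\ln Z_L(\mu',T)|&\le Cg^7 &&(L=g^{-12},\ \mu'\le2).\label{box}
\end{align}

\noindent\textit{Proof.} Write $v$ for the potential. We follow the idea of Dyson's lemma\cite{Dyson57,LY01}. The variational characterization of the scattering length\cite{LY01} gives, for $r>b$,
\[
\int_0^r\left(|\phi'|^2+\tfrac12v|\phi|^2\right)r'dr'\ge\frac{|\phi(r)|^2}{\ln(r/a')} .
\]
Let $Q$ be a square of side $\ell\ge8b$ and let $x_0\in Q$. Then $Q$ contains a quarter disc of radius $\ell/2$ centered at $x_0$. Apply the inequality along its rays, and average over the angle and over $\ell/4<r<\ell/2$. This controls $\int_D|\phi|^2$ on a set $D$ of area $c\ell^2$. The Poincar\'e inequality $\int_Q|\phi|^2\le C\int_D|\phi|^2+C\ell^2\int_Q|\nabla\phi|^2$ then yields
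\[
\int_Q\left(|\nabla\phi|^2+\tfrac12v(|x-x_0|)|\phi|^2\right)\ge\frac{c}{\ell^2\ln(\ell/a')}\int_Q|\phi|^2 .
\]
Choose $\ell$ to be a small multiple of $\sqrt g$, so that the coefficient on the right is at least 12.

Cover the box by at most $CL^2/g$ such cells, and write $H=\sum_i(-\Delta_i+\frac12\sum_{j\ne i}v_{ij})$. Each particle that shares its cell with another contributes at least 12, so $H\ge12N-CL^2/g$. Averaging this with $H\ge H_0=-\sum_i\Delta_i$ gives $H-\mu'N\ge\frac12H_0+N-CL^2/g$. The ideal gas on the right gives the upper bound in (\ref{apriori}). The vacuum gives $Z_L\ge1$.

Placing boxes side by side, separated by corridors of width $b$, shows that $T\ln Z_L\le(L+b)^2P$.

For the opposite bound we use geometric localization\cite{Lewin11}. Take translates $\chi_j$, on a square lattice of spacing $L-2d$, of a function supported in a square of side $L$. They can be chosen so that $\sum_j\chi_j^2=1$ and $\sum_j|\nabla\chi_j|^2\le C/d^2$. The map $\phi\mapsto(\chi_j\phi)_j$ is an isometry. It induces a number-preserving isometry $J$ from the Fock space of a large square into the tensor product of the Fock spaces of the small squares.

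Let $H_j$ be the Dirichlet Hamiltonians of the small squares. The identity $\sum_j|\nabla(\chi_j\phi)|^2=|\nabla\phi|^2+\sum_j|\nabla\chi_j|^2|\phi|^2$ and the bound $\sum_j\chi_j(x)^2\chi_j(x')^2\le1$ give $J^*(\sum_jH_j)J\le H+CN/d^2$. The min-max principle and the thermodynamic limit now give
\[
(L-2d)^2P(\mu'-C/d^2,T)\le T\ln Z_L(\mu',T).
\]
By (\ref{apriori}) and convexity, both $P$ and its slope in $\mu'$ are at most $C/g$ for $\mu'\le2$. The error in (\ref{box}) is therefore at most $C(d/L+d^{-2})/g$. Take $d=g^{-4}$. \hfill$\square$

\subsection{Comparison of two-body heat kernels.}

\noindent\textbf{Lemma 2.} \textit{Let $v,w$ be bounded repulsive potentials that vanish beyond $b$ and have the same scattering length $a'$. Let $h_v=-2\Delta+v$ on $L^2(\mathbb R^2)$. For $\tau\ge b^2$,}
\[
\|\ee^{-\tau h_v}-\ee^{-\tau h_w}\|\le Cb/\sqrt\tau .
\]

\noindent\textit{Proof.} By scaling, take $\tau=1$ and $b\le1$. Put $G_v=(h_v+1)^{-1}$ and $\rho=2b$, and let $B$ be the disc of radius $\rho$. We first show that $\|G_v-G_w\|\le Cb$. Radial functions and their orthogonal complement are invariant subspaces, and it suffices to use real test functions.

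Let $q_1,q_2$ be radial unit vectors, and put $u_1=G_vq_1$ and $u_2=G_wq_2$. Since $|u_i|\le G_0|q_i|$ and the kernel of $G_0$ is square integrable, $\|u_i\|_\infty\le C$. Green's identity outside $B$ gives
\begin{equation}\label{green}
\langle q_2,(G_v-G_w)q_1\rangle=\int_B(q_2u_1-u_2q_1)+4\pi\rho\,(u_1u_2'-u_2u_1')(\rho).
\end{equation}
The integral is $O(b)$ by the Cauchy-Schwarz inequality.

Let $\phi$ be the scattering solution of $v$ with $\phi(\rho)=1$. Then $0\le\phi\le1$ in $B$, and $\phi'(\rho)=\kappa=1/[\rho\ln(\rho/a')]$. Testing $h_vu_1=q_1-u_1$ against $\phi$ gives
\[
4\pi\rho\,|u_1'(\rho)-\kappa u_1(\rho)|=\Big|\int_B\phi\,(q_1-u_1)\Big|\le Cb .
\]
The same bound holds for $u_2$, with the same $\kappa$. The terms containing $\kappa$ cancel in the last term of (\ref{green}), which is therefore $O(b)$.

Now let $q$ be a unit vector with zero angular mean, and put $u=G_0q$. Choose $\chi$ equal to 1 for $r\le b$ and supported in $B$, with $0\le\chi\le1$ and $|\nabla\chi|\le C/b$. Use $(1-\chi)u$ as a trial function in the variational formula for $\langle q,G_vq\rangle$. This gives
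\[
0\le\langle q,(G_0-G_v)q\rangle\le2\|\nabla(\chi u)\|^2+\|\chi u\|^2\le C\int_B|\nabla u|^2\le Cb\,\|\nabla u\|_4^2\le Cb .
\]
Here we used the Poincar\'e inequality on circles, H\"older's inequality and $\|u\|_{H^2}\le C$. The same estimate holds for $w$, so $\|G_v-G_w\|\le Cb$.

Finally, $\ee^{-h_v}=\varphi(G_v)$ for a function $\varphi\in C_c^\infty(\mathbb R)$ that equals $\ee^{1-1/x}$ on $(0,1]$. Fourier inversion and $\|\ee^{itG_v}-\ee^{itG_w}\|\le|t|\,\|G_v-G_w\|$ complete the proof. \hfill$\square$

\subsection{Comparison of many-body spectra and pressures.}

Let $E_k(v)$ be the $k$-th eigenvalue of the Hamiltonian $H_v$ of $N\ge2$ bosons in a Dirichlet square of any size.

\medskip\noindent\textbf{Lemma 3.} \textit{Let $v,w$ be as in Lemma 2. If $E_k(v)\le E$ and $N^4(b^2E)^{1/8}$ is sufficiently small, then}
\[
E_k(w)\le E_k(v)+CN^4E\,(b^2E)^{1/8}.
\]

\noindent\textit{Proof.} Put $\theta=(b^2E)^{1/4}\le1$ and $\tau=\theta/E$. Then $\tau\ge b^2$ and $b/\sqrt\tau=\theta^{3/2}$.

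Let $\psi$ be a unit vector in the span of the first $k$ eigenfunctions of $H_v$, extended by zero. Then $\psi=\ee^{-H_v/E}\phi$ with $\|\phi\|\le3$. The Feynman-Kac formula gives $|\psi|\le\ee^{\Delta/E}|\phi|$ on $\mathbb R^{2N}$. Split this space orthogonally into coordinates $y\in\mathbb R^d$, with $d\le4$, and $y^\perp$. The free heat kernel factorizes, and its $y$ factor has squared $L^2$ norm $(E/8\pi)^{d/2}$. Hence
\[
\sup_y\int|\psi|^2dy^\perp\le CE^{d/2}.
\]

Let $X$ be Brownian motion with generator $\Delta$ on the time interval $[0,\tau]$. Let $\mathbb E$ denote its expectation, integrated over the starting point $x$. Suppose that an event $A$ is invariant under time reversal and has probability $\mathbb P_x(A)\le C\ee^{-c|y-y_0|^2/\tau}$. Then
\begin{equation}\label{rare}
\mathbb E\big[|\psi(X_0)\psi(X_\tau)|\mathbf 1_A\big]\le\int|\psi(x)|^2\,\mathbb P_x(A)\,dx\le C\theta^{d/2}.
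\end{equation}

Let $A_{ij}$ be the event that particles $i$ and $j$ come within distance $b$. Since $b\le\sqrt\tau$, its probability is at most $C\ee^{-c|x_i-x_j|^2/\tau}$. The probability of an intersection of two events is at most the geometric mean of their probabilities. Thus (\ref{rare}) applies in two cases:
\begin{itemize}
\item with $d=4$, to $A_{ij}\cap A_{lm}$ for two different pairs, which may share a particle;
\item with $d=3$, to the intersection of $A_{ij}$ with the event that particle $i$ or $j$ touches a given line bounding the box.
\end{itemize}

Let $I_l$ indicate that particle $l$ stays in the box, and let $\xi^v_{ij}=1-\exp[-\int_0^\tau v(|X^i_t-X^j_t|)\,dt]$, so that $0\le\xi^v_{ij}\le\mathbf 1_{A_{ij}}$. Then
\[
\langle\psi,\ee^{-\tau H_v}\psi\rangle=\mathbb E\Big[\overline{\psi(X_0)}\,\psi(X_\tau)\prod_lI_l\prod_{i<j}(1-\xi^v_{ij})\Big].
\]
The last product differs from $1-\sum_{i<j}\xi^v_{ij}$ by at most the sum of $\mathbf 1_{A_{ij}\cap A_{lm}}$ over different pairs. The same holds for $w$. By (\ref{rare}),
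\[
\langle\psi,(\ee^{-\tau H_v}-\ee^{-\tau H_w})\psi\rangle
=\sum_{i<j}\mathbb E\Big[\overline{\psi(X_0)}\,\psi(X_\tau)\,(\xi^w_{ij}-\xi^v_{ij})\prod_lI_l\Big]+O(N^4\theta^2).
\]

In the term $(i,j)$, removing the factor $I_iI_j$ costs $O(\theta^{3/2})$, again by (\ref{rare}). What remains is the expectation in $\psi$ of a tensor product. One factor is $\ee^{-\tau h_v}-\ee^{-\tau h_w}$, acting on $x_i-x_j$. The others are the heat semigroups of the center of mass and of the remaining particles, which are contractions. By Lemma 2 this term is $O(\theta^{3/2})$.

The min-max principle therefore gives $\ee^{-\tau E_k(w)}\ge\ee^{-\tau E_k(v)}-CN^4\theta^{3/2}$. Since $\tau E_k(v)\le1$, taking logarithms and dividing by $\tau$ proves the claim. \hfill$\square$

\medskip\noindent\textbf{Lemma 4.} \textit{For $\mu'\le2$, an admissible potential with coupling $\gamma(\alpha)$ has pressure $P(\mu',T)=\Pi(\alpha)+O(g^7)$, where $\Pi$ is evaluated at the same $\mu'$ and $T$.}

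\medskip\noindent\textit{Proof.} Take $L=g^{-12}$ and $M=C_1L^2/g=C_1g^{-25}$. The states with $H+N>M$ contribute at most
\[
\ee^{-M/2T}Z_L(2\mu'+1,2T)\le\exp[(CL^2/g-M)/2T]
\]
to $Z_L(\mu',T)$, by (\ref{apriori}). For a large constant $C_1$ this is at most $1/2$, and hence at most $Z_L/2$.

Suppose first that the potential is bounded. Apply Lemma 3 with $E=M$ to the remaining states; the sectors $N\le1$ do not depend on the potential. The hypothesis holds because $M^4(b^2M)^{1/8}=O(g^9)$. Exchanging the roles of the two potentials, we find that their values of $L^{-2}T\ln Z_L$ differ by at most
\[
L^{-2}\left[\ln2+CM^5(b^2M)^{1/8}\right]=O(g^8).
\]

For an unbounded potential $v$, apply this estimate to $\min(v,j)$ and let $j\to\infty$. By monotone convergence of quadratic forms\cite{Simon78}, the scattering lengths and the box eigenvalues converge. So do the matching step heights and the partition functions. Equation~(\ref{box}) completes the proof. \hfill$\square$

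\subsection{Equation of state to first order.}

We use the following theorem of Deuchert, Mayer and Seiringer\cite{DMS20} and Mayer and Seiringer\cite{MS20}, and need it only for hard discs. Let $\Lambda=|\ln(a'^2n)|$. As $a'^2n\to0$, uniformly for $n/T$ bounded below,
\begin{equation}\label{dms}
f(n)=f_0(n)+\frac{4\pi}{\Lambda}\left[2n^2-\Big(n-\frac{T}{4\pi}\ln\Lambda\Big)_+^2\right]\left[1+O\Big(\frac{\ln\ln\Lambda}{\ln\Lambda}\Big)\right].
\end{equation}
Here $f_0$ is the free energy of the ideal gas, with $f_0'(n)=T\ln(1-\ee^{-4\pi n/T})$.

Define $F(n)=f_0(n)+gW(n)-\mu n$. We have $n^2\le W\le2n^2$, $2n\le W'\le4n$ and $F''\ge2g$. The minimizer $n_*$ of $F$ solves
\begin{equation}\label{nstar}
\mu=T\ln(1-\ee^{-4\pi n_*/T})+gW'(n_*).
\end{equation}
If $n_*\ge1$, the first term on the right is at least $-1$, so $n_*\le1/g$. If $\mu=1$, then $n_*\ge1/4g$. Otherwise $T=1$, and $\mu\ge-K$ forces $n_*\ge c$. Thus $c\le n_*\le1/g$ in all cases.

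\medskip\noindent\textbf{Lemma 5.} \textit{Let $|t|$ and $|u|$ be sufficiently small. An admissible potential with coupling $g(1+t)$ satisfies}
\begin{equation}\label{master}
P(\mu+ugn_*,T)=-F(n_*)+ugn_*^2-tgW(n_*)+O\big((t^2+u^2+\epsilon^2)gn_*^2\big).
\end{equation}

\noindent\textit{Proof.} Since $g^7\ll\epsilon^2gn_*^2$, Lemma 4 reduces the claim to hard discs.

On the interval $[n_*/2,2n_*]$ we have $n/T\ge c$ and $|\ln n|\le C\ln(1/g)$. Hence $4\pi/\Lambda=g(1+t)[1+O(g\ln(1/g))]$ and $(T/4\pi)\ln\Lambda=n_c+O(T)$. Shifting $n_c$ by $O(T)$ affects $W$ only when $n\ge cT\ln(1/g)$, and then by $O(nT)=O(\epsilon^2n^2)$. On this interval, (\ref{dms}) therefore gives
\[
f(n)-(\mu+ugn_*)n=F(n)+tgW(n)-ugn_*n+O(\epsilon^2gn_*^2).
\]
The value at $n$ exceeds the value at $n_*$ by at least
\[
g(n-n_*)^2-C(|t|+|u|)gn_*|n-n_*|-C\epsilon^2gn_*^2 .
\]
This is positive at both endpoints. Since $f$ is convex, the global minimum lies inside the interval. By the same bound, the minimum differs from the value at $n_*$ by $O((t^2+u^2+\epsilon^2)gn_*^2)$. The pressure is minus this minimum. \hfill$\square$

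\medskip
Take $t=0$ and $u=0,\pm\epsilon$ in (\ref{master}). Convexity in $\mu$ shows that every equilibrium density of a potential with coupling $g$ satisfies
\begin{equation}\label{density}
n=n_*(1+O(\epsilon)),\qquad W(n)=W(n_*)(1+O(\epsilon)).
\end{equation}

\subsection{Determination of the anomaly.}

Let $|\mu'-\mu|\le\epsilon gn_*$ and $|\gamma(\alpha)-g|\le\epsilon g$. Put $h=\epsilon g$. At chemical potential $\mu'$, Eqs.~(\ref{born}) and (\ref{master}) give
\[
\Pi(\alpha\pm h)-\Pi(\alpha)=\mp\frac\pi2hW(n_*)+O(\epsilon^2gn_*^2).
\]
Since $\Pi$ is convex, both of its one-sided derivatives at $\alpha$ lie between these two difference quotients. Hence
\begin{equation}\label{slope}
\Pi'_\pm(\alpha)=-\frac\pi2W(n_*)(1+O(\epsilon)).
\end{equation}

By (\ref{dilate}), the couplings $\gamma_s$ lie within $Cg^2\ll\epsilon g$ of $g$. We may therefore integrate (\ref{slope}) between the steps that match $v$ and $v_s$. Using (\ref{dilate}), (\ref{born}) and Lemma 4, we obtain
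\begin{equation}\label{key}
s^{-2}P(s\mu',sT)-P(\mu',T)=-\frac{g^2}{4\pi}W(n_*)(1+O(\epsilon))\ln s+O(g^7).
\end{equation}

The function $\Phi(s)=P(s\mu,sT)$ is convex. For any equilibrium state, $\mu n+T\sigma=e+P$ is a subgradient of $\Phi$ at $s=1$. Take $\mu'=\mu$ and $s=1\pm g^4$ in (\ref{key}). Since $P\le C/g$ and $g^2W(n_*)\le2$, both choices give
\[
\frac{\Phi(s)-\Phi(1)}{s-1}=2P-\frac{g^2}{4\pi}W(n_*)(1+O(\epsilon))+O(g^3).
\]
The number $e+P$ lies between these two quotients. As $W(n_*)\ge c$, the term $O(g^3)$ is absorbed in the relative error. Together with (\ref{density}), this proves Eq.~(\ref{main}).

For (\ref{sharp}), Eqs.~(\ref{nstar}) and (\ref{master}) give
\[
P=P_0+g\,[n_*W'(n_*)-W(n_*)]+O(\epsilon^2gn_*^2).
\]
Here $P_0$ is the ideal pressure at density $n_*$. It lies between $cT^2$ and $CT^2$, because $n_*/T\ge c$. The bracket equals $n_*^2+\min(n_*,n_c)^2$.

If $n_*\le g^{-1/4}T$, then $gW(n_*)/P=O(\sqrt g)$. Otherwise $W(n_*)=n_*^2[1+O(g^{1/4}\ln(1/g))]$, so $gW(n_*)/P\le1+O(\epsilon)$. The ratio tends to 1 when $T^2/gn_*^2\to0$. This completes the proof of Theorem 1. \hfill$\square$

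\subsection{Obtaining the collapse and the local fluctuation.}

Multiply (\ref{key}) by $4\pi/T^2$. At $\mu'=\mu$, with (\ref{density}), this is Eq.~(\ref{pcollapse}).

The shift $T\delta=4\pi g^{3/2}n$ is smaller than $\epsilon gn_*$. Equation~(\ref{key}) therefore also gives
\[
|\tilde P(\tilde\mu',sT)-\tilde P(\tilde\mu',T)|\le Cg^2\tilde n^2\qquad\text{for }|\tilde\mu'-\tilde\mu|\le\delta .
\]
Since $\tilde n$ is a subgradient of the convex function $\tilde P$ with respect to $\tilde\mu$,
\[
\tilde n(\tilde\mu,sT)\le\frac{\tilde P(\tilde\mu+\delta,sT)-\tilde P(\tilde\mu,sT)}{\delta}\le\tilde n(\tilde\mu+\delta,T)+\frac{Cg^2\tilde n^2}{\delta}.
\]
The left difference quotient gives the lower bound in the same way. This proves Eq.~(\ref{ncollapse}) and Theorem 2. \hfill$\square$

\medskip
In scaled form, (\ref{nstar}) reads
\[
\tilde\mu=\ln(1-\ee^{-\tilde n_*})+\frac{g}{2\pi}\left[\tilde n_*+\min(\tilde n_*,\tilde n_c)\right].
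\]
The logarithm is $O(g)$ whenever $\tilde n_*\ge\tilde n_c$. It follows that $\tilde n_*=O(\ln(1/g))$ when $|\tilde\mu|=O(g\ln(1/g))$, as used for the fluctuation region. It also follows that $g\tilde n_*\to2\pi\tilde\mu_+$ as $g\to0$ at fixed $\tilde\mu$. Inserting this limit in (\ref{pcollapse}) gives Eq.~(\ref{limit}).

Finally, consider the step $w_\alpha$ with coupling $g$. In finite volume, minus the derivative of the pressure with respect to $\alpha$ is $b^{-2}$ times the mean number of pairs closer than $b$ per unit area. This equals $\pi/2$ times the pair density averaged over $r\le b$. By convexity, every thermodynamic limit point of this quantity lies between $-\Pi'_+$ and $-\Pi'_-$. Equations~(\ref{slope}) and (\ref{density}) show that the averaged pair density is $W(n)(1+O(\epsilon))$.

\end{document}
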